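\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Fact}{Fact}
\newtheorem{Definition}{Definition}

\newcommand{\ed}{\stackrel{d}{=}}
\newcommand{\R}{\mathbb R}
\newcommand{\Hp}{\mathbb H}
\newcommand{\Hc}{\overline{\mathbb H}}
\newcommand{\T}{\mathbb T}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\fB}{\mathfrak B}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\pf}{\noindent\emph{Proof.} }
\newcommand{\qed}{\hfill\rule{1ex}{1ex}\medskip}

\title{\bf Uniqueness and Endogeny for the Self-Consistent Equation of the
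Anderson Model on a Tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find all solutions of the \emph{recursive distributional equation} of
Abou-Chacra, Anderson and Thouless at a real energy. For every branching
number $K\ge2$, every energy, and every potential whose density is at most a
multiple of the Cauchy density, there is exactly one real solution and at most
one non-real solution. The real solution attracts all real initial laws. The
non-real solution, when it exists, attracts all other initial laws and is the
law of the boundary value of the Green function. This proves the picture put
forward by Miller and Derrida in 1994. We also show that the non-real solution
exists precisely when the real \emph{recursive tree process} fails to be
\emph{endogenous}.
\end{abstract}

\section{Introduction and the Main Result}
\label{Sec:Intro}

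A disordered model on a regular tree often reduces to a fixed-point problem
for a probability law, of the form
\begin{equation}
X\ed g(\xi;X_1,\dots,X_K).
\label{eq:general}
\end{equation}
The function $g$ and the law of $\xi$ are given, and $\xi,X_1,\dots,X_K$ are
independent, with each $X_j$ distributed as $X$. Following Aldous and
Bandyopadhyay \cite{AB}, we call (\ref{eq:general}) a \emph{recursive
distributional equation} (RDE).

Let $\T$ be the tree of finite words over $\{1,\dots,K\}$, with root
$\emptyset$, and let $|v|$ be the length of the word $v$. Attach i.i.d.\ copies
$\xi_v$ of $\xi$ to the vertices, and put $\cG_n=\sigma(\xi_v:|v|<n)$ and
$\cG=\sigma(\xi_v:v\in\T)$. For every solution $\nu$, Kolmogorov's theorem
gives variables $(X_v)_{v\in\T}$ such that
\begin{itemize}
\item[(i)] $X_v=g(\xi_v;X_{v1},\dots,X_{vK})$ for every $v$;
\item[(ii)] for every $n$, the variables $(X_x)_{|x|=n}$ are i.i.d.\ with law
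$\nu$ and independent of $\cG_n$.
\end{itemize}
This is the invariant \emph{recursive tree process} (RTP) with marginal $\nu$.

\begin{Definition}[\cite{AB}]
The RTP is \emph{endogenous} if $X_\emptyset$ agrees almost surely with a
$\cG$-measurable random variable.
\end{Definition}

For a given RDE one wants to know how many solutions there are, which initial
laws they attract, and which of them are endogenous. We answer these three
questions for the self-consistent equation of Anderson localization
\cite{AAT}, whose history is recalled in Section \ref{Sec:Background}.

\subsection{Main Result}

Fix $K\ge2$ and $E\in\R$. Throughout, $V$ is a real random variable with the
following property.
\begin{equation}
\mbox{$V$ has a density bounded by $A/(1+v^2)$, for some $A<\infty$.}
\tag{H}
\end{equation}
Uniform, Gaussian and Cauchy laws of any width are examples. Let
$\Hp=\{\im z>0\}$ and $\Hc=\Hp\cup\R$. The equation is
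\begin{equation}
Z\ed\frac{1}{V-E-(Z_1+\dots+Z_K)}\qquad\mbox{on }\Hc .
\label{eq:RDE}
\end{equation}
Write $T\nu$ for the law of the right-hand side when the $Z_j$ have law $\nu$.
A law $\nu$ on $\Hc$ is \emph{real} if $\nu(\R)=1$, and \emph{non-real}
otherwise. Convergence of laws means weak convergence.

For $z\in\Hc$, let $m_z$ be the law of $\re z+Y\im z$, where $Y$ is standard
Cauchy. For $z\in\Hp$, let
\[
G(z)=\langle\delta_\emptyset,(\mathcal H-z)^{-1}\delta_\emptyset\rangle ,
\]
where $\mathcal H$ is the adjacency operator of $\T$ plus the i.i.d.\
potential $(V_v)_{v\in\T}$. These same $V_v$ serve as the variables $\xi_v$ of
every RTP below.

\begin{Theorem}
\label{Thm:main}
Assume {\rm(H)}, and let $K\ge2$ and $E\in\R$ be arbitrary.
\begin{itemize}
\item[(a)] The RDE (\ref{eq:RDE}) has exactly one real solution $\mu$, and
$T^n\lambda\to\mu$ for every real law $\lambda$.
\end{itemize}
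Let $(X_v)$ be the RTP with marginal $\mu$. There is a $\cG$-measurable
$\Hc$-valued random variable $\Gamma$ such that the conditional law of
$X_\emptyset$ given $\cG$ is $m_\Gamma$, and the following hold.
\begin{itemize}
\item[(b)] If this RTP is endogenous, then $\Gamma=X_\emptyset$, the only
solution on $\Hc$ is $\mu$, and $T^n\nu\to\mu$ for every law $\nu$ on $\Hc$.
\item[(c)] If it is not endogenous, then $\im\Gamma>0$ a.s., and there are
exactly two solutions on $\Hc$, namely $\mu$ and the law $\mu^*$ of $\Gamma$.
We have $T^n\nu\to\mu^*$ for every non-real $\nu$. The RTP with marginal
$\mu^*$ is endogenous, with root variable $\Gamma$.
\item[(d)] In both cases $G(z)\to\Gamma$ in probability as $z\to E$ within
$\Hp$.
\end{itemize}
\end{Theorem}

Thus the onset of absolutely continuous spectrum is the loss of endogeny for a
real-valued recursion.

\begin{Corollary}
\label{Cor}
The set $\mathcal N$ of energies at which the real RTP is not endogenous is
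open. Almost surely, the absolutely continuous part of the spectral measure of
$\mathcal H$ at the root is equivalent to Lebesgue measure on $\mathcal N$.
\end{Corollary}

\subsection{Outline of the Paper}

Section \ref{Sec:Background} describes earlier work. Section \ref{Sec:Review}
reviews the Cauchy projection and puts a complex structure on the set of real
laws. In Section \ref{Sec:Real} we use the fact that $T$ is holomorphic for
this structure to prove part (a). Section \ref{Sec:Proof} completes the proof,
and Section \ref{Sec:Remarks} comments on its scope. Standard facts from
function theory are collected in the appendix.

\section{Background and Motivation}
\label{Sec:Background}

Let $G_v(z)$ be the analogue of $G(z)$ for the subtree rooted at $v$. The
resolvent identity gives
\begin{equation}
G_v(z)=\frac1{V_v-z-\sum_jG_{vj}(z)} .
\label{eq:green}
\end{equation}
So the law of $G(z)$ solves (\ref{eq:RDE}) with $z$ in place of $E$. When
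$\im z>0$ the solution is known to be unique; see \cite{BL} and \cite{DS}.
Spectral properties, however, are decided on the real axis.

Abou-Chacra, Anderson and Thouless \cite{AAT} based their theory of
localization on a real solution of (\ref{eq:RDE}) and its stability under a
small imaginary perturbation. Miller and Derrida \cite{MD}, working with the
variable $1/Z$, gave a non-rigorous description of all the solutions. There
should be one fixed distribution, a real one, in the localized region. In the
extended region there should be two, one real and one complex, and the initial
law should select between them. They also observed that a complex solution
produces a real one when each point is replaced by a Cauchy law. This
description underlies the numerical solution of (\ref{eq:RDE}) by iteration.

Rigorous information about the solutions at real energies has been mostly
perturbative. Acosta and Klein \cite{AK} studied potentials close to the
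Cauchy law. At weak disorder, the law of the Green function is controlled up
to the real axis in \cite{Klein,ASW,FHS,DS}. The non-perturbative criterion of
Aizenman and Warzel \cite{AW} concerns the boundary values $G(E+i0)$ at almost
every energy, and does not address other solutions of (\ref{eq:RDE}). Bapst
\cite{Bapst} accordingly selects a real solution as a limit of Green
functions.

The closest result we know is due to Aggarwal and Lopatto \cite{AL}. They
point out that uniqueness of the real solution was not previously known. They
obtain it, in the course of constructing mobility edges, when $K$ is large, the
disorder is of order $K\log K$, and the density satisfies (H) together with
further regularity conditions. Theorem \ref{Thm:main} places no restriction on
$K$, on the energy or on the strength of the disorder, and it also covers the
non-real solutions.

Several of our tools are borrowed. The Cauchy projection comes from \cite{MD}
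and is also used in \cite{DS}. Hyperbolic geometry was brought to this
recursion in \cite{FHS}. The current conservation identity (\ref{eq:ward}), the
zero-one law for $\im Z$, and the comparison of $\im G$ with its quantiles are
familiar from \cite{ASW,AW}. The contraction principle in Section
\ref{Sec:Real} is that of Earle and Hamilton \cite{EH}.

\section{Review of the Cauchy Projection}
\label{Sec:Review}

Put $W=E-V$ and $W_v=E-V_v$, and let $\rho$ be the density of $W$. The
recursion becomes $Z=-1/(W+\sum_jZ_j)$. Write $m=m_i$ for the standard Cauchy
law, so that (H) says $\rho\le Cm$. We identify a measure with its density, and
$c,C$ denote positive constants that may change from line to line. If $J$ is
the push-forward by $x\mapsto-1/x$, then $Jm=m$, and for real $\lambda$
\[
T\lambda=J(\rho*\lambda^{*K}).
\]

Let $f(z)=(z-i)/(z+i)$. Let $\cA$ be the algebra of functions that are
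holomorphic on $\Hp$ and continuous on $\Hc\cup\{\infty\}$. A law on $\R$ is
determined by the moments $\int f^k$, $k\ge1$, since these are its Fourier
coefficients on the unit circle. The \emph{Cauchy projection} of a law $\nu$ on
$\Hc$ is the real law
\[
\Pi\nu=\int m_z\,\nu(dz).
\]

Given real numbers $w=(w_v)_{|v|<n}$ and boundary values $z=(z_x)_{|x|=n}$ in
$\Hc$, define $z_v=-1/(w_v+\sum_jz_{vj})$ for $|v|<n$. Put
$F_n(w,z)=z_\emptyset$, provided that no denominator vanishes. Call a law
\emph{diffuse} if it has no atom on $\R$. If the $z_x$ are independent with
diffuse laws, then by induction so are the values at each higher level. Hence,
for \emph{every} $w$, almost surely no denominator vanishes. For diffuse $\nu$
and bounded continuous $g$ we may therefore define
\[
P_n^\nu g(w)=\int g(F_n(w,z))\prod_{|x|=n}\nu(dz_x).
\]

\begin{Lemma}
\label{Lem:basic}
\begin{itemize}
\item[(a)] $T$ is continuous. Each $T\nu$ is diffuse and satisfies
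$T\nu(\R)=\nu(\R)^K$ and $T\nu(|z|>t)\le2\|\rho\|_\infty/t$.
\item[(b)] $\Pi$ is continuous, $\Pi T=T\Pi$, and $\int g\,d\nu=\int
g\,d\Pi\nu$ for $g\in\cA$.
\item[(c)] For diffuse $\nu$ and $g\in\cA$ we have $P_n^\nu g=P_n^{\Pi\nu}g$.
This function is continuous in $w$. For fixed $w$ it is continuous in the
diffuse law $\nu$.
\end{itemize}
\end{Lemma}

\pf The real part of $W+\sum_jZ_j$ has a density bounded by
$\|\rho\|_\infty$, and its imaginary part vanishes only if all the $Z_j$ are
real. This gives (a). By Fact \ref{F:cauchy}(ii) and induction, the image of
$\bigotimes_xm_{z_x}$ under $F_n(w,\cdot)$ is $m_{F_n(w,z)}$. Together with
Fact \ref{F:cauchy}(i), this gives the identities in (b) and (c). The
continuity statements hold because the maps involved are continuous almost
everywhere for the limiting law. \qed

For a finite real signed measure $\sigma$ on $\R$ put
\[
S_\sigma(z)=\int\frac{\sigma(dx)}{x-z},\qquad
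\|\sigma\|=\sup_{z\in\Hp}|z+i|^2|S_\sigma(z)| .
\]
Let $\fB$ be the space of those $\sigma$ for which $\|\sigma\|<\infty$. Its
elements have total mass zero and satisfy $|\sigma|\le\|\sigma\|m$. Although
they are real measures, $\fB$ is a \emph{complex} Banach space: for
$\zeta\in\mathbb C$ we let $\zeta\cdot\sigma$ be the real measure with transform
$\zeta S_\sigma$ (Fact \ref{F:B}). The next lemma compares boundary conditions
uniformly in the depth of the tree.

\begin{Lemma}
\label{Lem:schwarz}
Let $\alpha$ and $\beta$ be diffuse real laws with $\alpha\ge cm$ and
$\sigma=\beta-\alpha\in\fB$.
\begin{itemize}
\item[(a)] If $\|\sigma\|<c$, then $|P_n^\beta f(w)-P_n^\alpha
f(w)|\le2\|\sigma\|/c$ for all $n$ and $w$.
\item[(b)] If $\beta\ge cm$ and $\|\sigma\|\le L$, then $T^n\beta\le
C\,T^n\alpha$ for all $n$, where $C$ depends only on $c$ and $L$.
\end{itemize}
\end{Lemma}

\pf Put $\alpha_\zeta=\alpha+\bar\zeta\cdot\sigma$, and fix $g\in\cA$. We claim
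that $P_n^{\alpha_\zeta}g(w)$ is a polynomial in $\zeta$. Indeed, as a function
of one boundary variable, the others being fixed and real, $g\circ F_n$ is $g$
composed with an automorphism of $\Hp$, so it lies in $\cA$. Expand the product
measure. By Fact \ref{F:B}(ii), each factor $\bar\zeta\cdot\sigma$ may be
replaced by $\sigma$ at the price of a scalar factor $\zeta$. This proves the
claim.

For (a), note that $\alpha_\zeta$ is a probability measure when
$|\zeta|<c/\|\sigma\|$. With $g=f$, the polynomial is bounded by $1$ on this
disc, and Schwarz's lemma applies.

For (b), $\alpha_\zeta$ is a probability measure whenever $\zeta$ is within
distance $c/L$ of $[0,1]$. Let $g$ be a polynomial in $f$ with $\re g\ge0$ on
$\R$. Then $\zeta\mapsto\int\re g\,dT^n\alpha_\zeta$ is non-negative and
harmonic on this domain. Harnack's inequality bounds its value at $1$ by $C$
times its value at $0$. The functions $\re g$ are uniformly dense among the
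non-negative continuous functions on $\R\cup\{\infty\}$, so (b) follows. \qed

\section{Uniqueness of the Real Solution}
\label{Sec:Real}

\begin{Theorem}
\label{Thm:real}
There is a unique real solution $\mu$, and $T^n\lambda\to\mu$ for every real
law $\lambda$. In addition:
\begin{itemize}
\item[(i)] if $\bP(|W|<2\sqrt K)>0$, then $\mu\ge cm$, and there is $\theta<1$
with $\|T^n\lambda-\mu\|\le C\theta^n$ for all $n\ge4$ and all real $\lambda$;
\item[(ii)] otherwise the RTP with marginal $\mu$ is endogenous.
\end{itemize}
\end{Theorem}

\subsection{Proof of Theorem \ref{Thm:real}}

We use Propositions \ref{Prop:upper} and \ref{Prop:lower}, which are proved
independently in Section \ref{Sec:Technical}. They provide a compact
$T$-invariant set $\cK$ of real laws that contains $T^2\lambda$ for every real
$\lambda$. For $\lambda\in\cK$ let $q_\lambda$ be the continuous density of
$\rho*\lambda^{*K}$, and put $U_\lambda=\{q_\lambda>0\}$. The argument turns on
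whether $q_\lambda(0)>0$, that is, on whether the denominator of the recursion
has positive density at zero.

\medskip\noindent{\bf Case 1: $\bP(|W|<2\sqrt K)>0$.}
For $|w|<2\sqrt K$, the map $\phi(y)=w-K/y$ of $\R\cup\{\infty\}$ is conjugate
to a rotation through the angle $2\arccos(w/(2\sqrt K))$. The set
$\supp\rho\cap(-2\sqrt K,2\sqrt K)$ is uncountable, so we may choose $w$ in it
for which the rotation is irrational.

Suppose that $\lambda\in\cK$ and $q_{T^j\lambda}(0)=0$ for all $j\ge0$. By
Proposition \ref{Prop:lower}(c),
\[
\phi^j(U_\lambda)\subset U_{T^j\lambda}\subset\R\setminus\{0\}
\qquad\mbox{for all }j\ge0.
\]
This is impossible, since the images of a non-empty open set under an
irrational rotation cover the circle. Hence the open sets
$\{\lambda:q_{T^j\lambda}(0)>1/l\}$, for $j\ge0$ and $l\ge1$, cover $\cK$. A
finite subcover and Proposition \ref{Prop:lower}(b) give $N\ge4$ and $c>0$ such
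that
\begin{equation}
T^N\lambda\ge cm\qquad\mbox{for every real }\lambda .
\label{eq:interior}
\end{equation}

Take $\alpha=T^Nm$, and let $C_1$ be the constant of Proposition
\ref{Prop:upper}(b). The set
\[
\cD=\{\sigma\in\fB:\ \|\sigma\|<C_1+1,\ \ \alpha+\sigma\ge c'm
\mbox{ for some }c'>0\}
\]
is bounded, open and convex. By Proposition \ref{Prop:upper}(c), the map
$h(\sigma)=T^N(\alpha+\sigma)-\alpha$ is holomorphic on $\cD$. We have
$\|h(\sigma)\|\le C_1$ and $\alpha+h(\sigma)\ge cm$. So $\cD$ contains the ball
of radius $\min(c,1)/2$ around every point of $h(\cD)$. By Fact \ref{F:EH},
the diameter of $h^n(\cD)$ decays geometrically.

Now $T^N\lambda-\alpha\in\cD$ for every real $\lambda$. Therefore the
decreasing sets $\{T^n\lambda:\lambda\mbox{ real}\}$, $n\ge4$, have diameter at
most $C\theta^n$ for $\|\cdot\|$. This norm dominates total variation, so all
orbits converge to one law $\mu$, which is a fixed point by continuity. It
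belongs to each of these sets, and $\mu\ge cm$ by (\ref{eq:interior}). This
settles Case 1.

\medskip\noindent{\bf Case 2: $|W|>2\sqrt K$ almost surely.}
Let $\Delta=\{z\in\Hc:|z|\le K^{-1/2}\}$. For inputs in $\Delta$ the
denominator has modulus at least $|W|-\sqrt K>\sqrt K$, so the output lies in
$\Delta$. Two sets of inputs in $\Delta$ give outputs satisfying
\[
|Z-Z'|\le(|W|-\sqrt K)^{-2}\sum_j|Z_j-Z_j'|,
\]
and $K\,\bE(|W|-\sqrt K)^{-2}<1$. Thus $T$ is a strict contraction of the laws
on $\Delta$ in the $L^1$ Wasserstein distance. Its fixed point $\mu$ is real,
because real laws are preserved. The same estimate shows that the root of the
RTP is the $L^1$ limit of $F_n(W,0)$, which proves (ii). It remains to show
that $\mu$ attracts all real laws.

\begin{Lemma}
\label{Lem:gap1}
If $n_k\to\infty$ and $\lambda_k\ge cm$ are real laws, with $c>0$ fixed, then
$T^{n_k}\lambda_k\to\mu$.
\end{Lemma}

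\pf Take $z=i/\sqrt K$. Then $T^nm_z=\Pi T^n\delta_z\to\mu$. By Propositions
\ref{Prop:upper}(b) and \ref{Prop:lower}(b), Lemma \ref{Lem:schwarz}(b) applies
to $T^4m_z$ and $T^4\lambda_k$ with constants independent of $k$. Hence
$T^n\lambda_k\le C\,T^nm_z$ for $n\ge4$.

For fixed $j$, every limit point of $T^{n_k-j}\lambda_k$ is therefore at most
$C\mu$, and so is carried by $\Delta$. Thus every limit point of
$T^{n_k}\lambda_k$ is, for each $j$, the image under $T^j$ of a law on
$\Delta$. By the contraction it equals $\mu$. \qed

\begin{Lemma}
\label{Lem:gap2}
Let $\lambda_0,\lambda_1,\dots\in\cK$ satisfy $T\lambda_{n+1}=\lambda_n$ and
$q_{\lambda_n}(0)=0$ for all $n\ge0$. Then $\lambda_0=\mu$.
\end{Lemma}

\pf By Proposition \ref{Prop:lower}(a) there are $r,p>0$ and a bounded sequence
$(y_n)$ such that $q_{\lambda_{n+1}}\ge p$ on $[y_n-2r,y_n+2r]$. Fix $n$. Let
$(D_x)_{|x|=n}$ be i.i.d.\ with density $q_{\lambda_{n+1}}$, independent of the
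potentials, and put $B_x=\mathbf 1\{|D_x-y_n|\le r\}$. Define
\[
\psi(t)=F_n\bigl(W,(-1/(D_x+tB_x))_{|x|=n}\bigr).
\]
This is a rational function that maps $\Hp$ into $\Hc$, and $\psi(0)$ has law
$\lambda_0$.

For real $t$ with $|t|<r$, all the numbers $D_x+tB_x$ lie in
$U_{\lambda_{n+1}}$. By Proposition \ref{Prop:lower}(c) and induction, the
denominators at level $k$ lie in $U_{\lambda_{k+1}}$, which does not contain
$0$. So $\psi(t)=-1/y$ for some $y\in U_{\lambda_1}$. One more application of
that proposition gives
\[
w+\psi(t)-(K-1)/y'\ne0\qquad\mbox{for all }w\in\supp\rho,\ y'\in U_{\lambda_1}.
\]
Consequently $\psi$ omits, on $(-r,r)$, a fixed interval $(x_0-\ell,x_0+\ell)$
that does not depend on $n$.

The function $h=1/(x_0-\psi)$ is thus bounded by $1/\ell$ on $(-r,r)$. Fact
\ref{F:julia} gives $|h(i\varepsilon)-h(0)|\le4\varepsilon/(r\ell)$. Since
$u\mapsto f(x_0-1/u)$ is Lipschitz on $\Hc$, we obtain
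\begin{equation}
|f(\psi(i\varepsilon))-f(\psi(0))|\le C\varepsilon ,
\label{eq:close}
\end{equation}
with $C$ independent of $n$ and $\varepsilon$.

The law of $\psi(i\varepsilon)$ is $T^n\nu_{n,\varepsilon}$, where
$\nu_{n,\varepsilon}$ is the law of $-1/(D_x+i\varepsilon B_x)$. The latter law
gives mass at least $2rp$ to a compact subset of $\Hp$ that does not depend on
$n$. So $\Pi\nu_{n,\varepsilon}\ge c(\varepsilon)m$, and Lemma \ref{Lem:gap1}
shows that $\Pi T^n\nu_{n,\varepsilon}\to\mu$ as $n\to\infty$. By
(\ref{eq:close}) and Lemma \ref{Lem:basic}(b),
\[
\Bigl|\int f^k\,d\lambda_0-\int f^k\,d\mu\Bigr|\le Ck\varepsilon
\qquad(k\ge1).
\]
Let $\varepsilon\to0$. \qed

Finally, let $\lambda\in\cK$. If $q_{T^j\lambda}(0)>0$ for some $j$, then
$T^{j+2}\lambda\ge cm$, and Lemma \ref{Lem:gap1} gives $T^n\lambda\to\mu$.
Otherwise $q_{\lambda'}(0)=0$ for every limit point $\lambda'$ of
$(T^n\lambda)$. By compactness, each limit point is the image under $T$ of
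another one, so Lemma \ref{Lem:gap2} shows that all of them equal $\mu$. This
proves Theorem \ref{Thm:real}. \qed

\subsection{Some Technical Details}
\label{Sec:Technical}

\begin{Proposition}
\label{Prop:upper}
There are constants $C_0$ and $C_1$ with the following properties.
\begin{itemize}
\item[(a)] Let $\cK$ be the set of real laws $\lambda\le C_0m$ whose density is
also at most $\|\rho\|_\infty/x^2$. Then $\cK$ is compact, $T\cK\subset\cK$,
and $T^2\lambda\in\cK$ for every real $\lambda$.
\item[(b)] $\|T^4\lambda-T^4\lambda'\|\le C_1$ for all real $\lambda,\lambda'$.
\item[(c)] If $\alpha=T^4\lambda$ with $\lambda$ real, then
$\sigma\mapsto T(\alpha+\sigma)-\alpha$ extends to a continuous polynomial map
of the complex Banach space $\fB$ into itself.
\end{itemize}
\end{Proposition}

\pf (a) The density of $\rho*\lambda^{*K}$ is at most $\|\rho\|_\infty$, so
that of $T\lambda$ is at most $\|\rho\|_\infty/x^2$. Suppose that $\lambda$
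itself satisfies this last bound. If a sum of $K+1$ terms equals $y$, then some
term has modulus at least $|y|/(K+1)$. Splitting the convolution accordingly
bounds the density of $\rho*\lambda^{*K}$ by $C/y^2$. Hence
$\rho*\lambda^{*K}\le C_0m$, and so $T\lambda\le C_0m$. The set $\cK$ is tight
and closed.

(b) Let $\lambda,\lambda'\in\cK$ and $\sigma_j=T^j\lambda-T^j\lambda'$. By
(a), it suffices to bound $\|\sigma_2\|$. We have
$\sigma_{j+1}=J(\sigma_j*\kappa_j)$, where
\[
\kappa_j=\rho*\sum_{a+b=K-1}(T^j\lambda)^{*a}*(T^j\lambda')^{*b}\le Cm .
\]
Since $|\sigma_j|\le C_0m$, Plancherel's theorem bounds the $L^2$ norm of
$S_{\sigma_j}$ on every horizontal line by a constant. Cauchy--Schwarz then
gives $|S_{\sigma_0*\kappa_0}|\le C$ on $\Hp$. By Fact \ref{F:B}(iv),
$|S_{\sigma_1}(z)|\le C|z|^{-2}$.

Now consider $S_{\sigma_1*\kappa_1}(z)=\int S_{\sigma_1}(z-y)\kappa_1(y)\,dy$.
Where $|z-y|\ge1$, we have $|S_{\sigma_1}(z-y)|\le C|z-y+i|^{-2}$, and Fact
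\ref{F:cauchy}(iv) bounds this part of the integral by $C|z+i|^{-2}$. Where
$|z-y|<1$, we have $\kappa_1(y)\le C|z+i|^{-2}$, and Cauchy--Schwarz gives the
same bound. So $\|\sigma_1*\kappa_1\|\le C$, and $J$ preserves the norm.

(c) The map in question is
\[
\sigma\mapsto(T\alpha-\alpha)+\sum_{k=1}^K\binom Kk
J\bigl(\rho*\alpha^{*(K-k)}*\sigma^{*k}\bigr).
\]
The first term is in $\fB$ by (b). For $0\le\kappa\le Cm$, Fact \ref{F:B} shows
that $(\sigma_1,\dots,\sigma_k)\mapsto\kappa*\sigma_1*\dots*\sigma_k$ is bounded
and complex-linear in $\sigma_1$. By symmetry it is complex-linear in every
variable. Also $J$ is a complex-linear isometry. \qed

\begin{Proposition}
\label{Prop:lower}
\begin{itemize}
\item[(a)] The functions $q_\lambda$, $\lambda\in\cK$, are uniformly
equicontinuous and bounded by $C/(1+y^2)$. The map $\lambda\mapsto q_\lambda(0)$
is continuous on $\cK$.
\item[(b)] If $\lambda\in\cK$ and $q_\lambda(0)\ge s>0$, then $T^2\lambda\ge
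c(s)m$. If $\lambda\ge sm$ is any real law, then $T\lambda\ge c(s)m$. Here
$c(s)>0$ does not depend on $\lambda$.
\item[(c)] If $\lambda\in\cK$, $y_1,\dots,y_K\in U_\lambda\setminus\{0\}$ and
$w\in\supp\rho$, then $w-\sum_j1/y_j\in U_{T\lambda}$.
\end{itemize}
\end{Proposition}

\pf (a) The densities of the laws $\lambda^{*K}$ are uniformly bounded. Hence
\[
|q_\lambda(y+t)-q_\lambda(y)|\le C\|\rho(\cdot+t)-\rho\|_1 .
\]
Continuity in $\lambda$ follows on approximating $\rho$ in $L^1$ by continuous
functions of compact support. The upper bound was obtained in the previous
proof.

(b) By equicontinuity, $q_\lambda\ge s/2$ on $[-1/R,1/R]$ for some $R=R(s)$. So
$T\lambda\ge c\tau$, where $\tau$ is the restriction of $m$ to $\{|x|\ge R\}$.
We have $\tau*\tau\ge cm$. To see this at a point $y$, restrict the convolution
integral to $[R,R+1]$ if $|y|\ge2R+1$, and to $[3R+1,3R+2]$ otherwise. Since
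$K\ge2$, Fact \ref{F:cauchy}(iii) now gives $\rho*\tau^{*K}\ge cm$, and hence
$T^2\lambda\ge cm$. The second assertion follows in the same way from
$\rho*m^{*K}\ge cm$.

(c) The density of $T\lambda$ is bounded below near each point $-1/y_j$. So
that of $(T\lambda)^{*K}$ is bounded below near $-\sum_j1/y_j$. Every
neighbourhood of $w$ has positive $\rho$-measure. The continuous function
$q_{T\lambda}$ is therefore bounded below near $w-\sum_j1/y_j$. \qed

\section{Proof of Theorem \ref{Thm:main}}
\label{Sec:Proof}

Part (a) is contained in Theorem \ref{Thm:real}. For the real RTP put
\[
M_n=\bE[f(X_\emptyset)\mid\cG_n]=P_n^\mu f(W),\qquad
M=\bE[f(X_\emptyset)\mid\cG],\qquad \Gamma=f^{-1}(M).
\]
Then $M_n\to M$ in $L^2$. Since $|f(X_\emptyset)|=1$, we have $X_\emptyset=\Gamma$
almost surely on $\{|M|=1\}$. In particular $\Gamma$ is finite, and the RTP is
endogenous if and only if
\[
e_*:=1-\bE|M|^2=0 .
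\]
For a law $\nu$ on $\Hc$ put $e(\nu)=\int(1-|f|^2)\,d\nu$. This is positive
exactly when $\nu$ is non-real.

\subsection{Convergence of the Iteration}

Let $\nu$ be diffuse. Take i.i.d.\ boundary values $(Z_x)_{|x|=n}$ of law $\nu$,
independent of the potentials, and let $Z=F_n(W,(Z_x))$. The fluctuation caused
by the boundary is
\begin{equation}
v_n(\nu):=\bE\,\mathrm{Var}(f(Z)\mid\cG_n)=1-e(T^n\nu)-\bE|P_n^\nu f(W)|^2 .
\label{eq:var}
\end{equation}
As a function of $u_x=f(Z_x)$ alone, $f(Z)$ is a M\"obius map $\Phi_x$ of the
unit disc into itself. Write
\[
\Phi_x(u)=\Phi_x(0)+\frac{a_xu}{1-b_xu},\qquad R_x=\frac{|a_x|}{1-|b_x|^2}.
\]
Here $|b_x|<1$, and $R_x$ is the radius of the image disc, so $|a_x|\le
R_x\le1$. The pair $(a_x,b_x)$ is independent of $u_x$.

\begin{Lemma}
\label{Lem:var}
If $\nu$ is diffuse and non-real, and $\Pi\nu\le C_0m$, then
\[
v_n(\nu)\le C_0\sum_{|x|=n}\bE[|a_x|R_x],\qquad
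\sum_{|x|=n}\bE|a_x|\le\frac{4\,e(T^n\nu)}{e(\nu)} .
\]
\end{Lemma}

\pf The Efron--Stein inequality \cite{Steele} bounds the variance of a function
of independent variables by the sum of the expected variances in the separate
variables. Applied given $\cG_n$, it yields
\[
v_n(\nu)\le\sum_x\bE|\Phi_x(u_x)-\Phi_x(0)|^2
\le\sum_x\bE\Bigl[|a_x|R_x\frac{1-|b_x|^2}{|1-b_xu_x|^2}\Bigr].
\]
For $|b|<1$ let $g=(1+bf)/(1-bf)\in\cA$. Then $(1-|b|^2)/|1-bf|^2\le\re g$, and
\[
\int\re g\,d\nu=\int\re g\,d\Pi\nu\le C_0\int\re g\,dm=C_0\re g(i)=C_0 .
\]
This proves the first inequality.

Write $v\prec x$ if $v$ is a strict ancestor of $x$. Iterating
$\im(-1/D)=\im D/|D|^2$ gives
\begin{equation}
\im F_n=\sum_{|x|=n}|\partial_xF_n|\,\im z_x,\qquad
\partial_xF_n=\prod_{v\prec x}z_v^2 .
\label{eq:ward}
\end{equation}
Since $1-|f(z)|^2=2|f'(z)|\im z$, this identity becomes
\[
1-|f(Z)|^2=\sum_x|\Phi_x'(u_x)|(1-|u_x|^2)\ge\frac14\sum_x|a_x|(1-|u_x|^2).
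\]
Taking expectations proves the second inequality. \qed

\begin{Proposition}
\label{Prop:conv}
Let $\nu$ be a law on $\Hc$, assumed non-real if $e_*>0$, and put
$\nu_n=T^n\nu$. Let $Z^{j,n}$ be the root value at depth $j$ with i.i.d.\
boundary values of law $\nu_n$. Then
\[
\lim_{l\to\infty}\ \limsup_{n\to\infty}\ \bE|f(Z^{2l,n})-M_{2l}|^2=0 .
\]
\end{Proposition}

\pf We have
\[
\bE|f(Z^{j,n})-M_j|^2=v_j(\nu_n)+\bE|P_j^{\nu_n}f(W)-M_j|^2 .
\]
By Theorem \ref{Thm:real}, $\Pi\nu_n=T^n\Pi\nu\to\mu$. So by Lemma
\ref{Lem:basic}(c) the last term tends to zero as $n\to\infty$, for each fixed
$j$. If $e_*=0$, then (\ref{eq:var}) gives $\limsup_nv_j(\nu_n)\le1-\bE|M_j|^2$.
This tends to zero as $j\to\infty$, and we are done.

Suppose now that $e_*>0$. Then alternative (i) of Theorem \ref{Thm:real} holds.
Lemma \ref{Lem:var} applies to each $\nu_n$ with $n\ge2$. We proceed in three
steps.

\medskip\noindent\emph{Step 1: $e(\nu_n)$ stays away from zero.}
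We have $\mu\ge cm$ and $\|\Pi\nu_k-\mu\|\to0$. By Lemmas \ref{Lem:basic}(c)
and \ref{Lem:schwarz}(a), we can fix $k\ge4$ such that
\[
|P_j^{\nu_k}f(W)-M_j|\le e_*/8\qquad\mbox{for all }j .
\]
Then $\bE|P_j^{\nu_k}f(W)|^2\le\bE|M_j|^2+e_*/4\le1-3e_*/4$. Combining
(\ref{eq:var}) with Lemma \ref{Lem:var} and $R_x\le1$, we get
\[
\frac{3e_*}4-e(\nu_{k+j})\le v_j(\nu_k)\le\frac{4C_0\,e(\nu_{k+j})}{e(\nu_k)}
\qquad\mbox{for all }j .
\]
Hence there is $c_*>0$ such that $e(\nu_n)\ge c_*$ for all $n\ge k$.

\medskip\noindent\emph{Step 2: little mass remains near the real axis.}
The sequence $(\nu_n)$ is tight. Each of its limit points $\nu'$ satisfies
$e(\nu')\ge c_*$, and so $\nu'(\R)\le1-c_*$. For every $j$, each limit point is
the image under $T^j$ of another one. Lemma \ref{Lem:basic}(a) therefore gives
$\nu'(\R)\le(1-c_*)^{K^j}$ for every $j$, that is, $\nu'(\R)=0$.

Put $\varepsilon=K^{-5}/8$. It follows that there are $\delta>0$ and $n_0\ge k$
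such that
\begin{equation}
\nu_n(\im z<\delta)\le\varepsilon\qquad\mbox{for all }n\ge n_0 .
\label{eq:away}
\end{equation}
Indeed, otherwise some limit point would give mass at least $\varepsilon$ to
$\R$.

\medskip\noindent\emph{Step 3: the image discs are small.}
Take depth $j=2l$ and boundary law $\nu_n$, with $n\ge n_0$. Fix $x$ with
$|x|=j$, and let $\emptyset=x_0,\dots,x_j=x$ be the path to it. Let $Y_s$ be the
sum of the values at the $K-1$ siblings of $x_s$. The variables $Y_1,\dots,Y_j$
come from disjoint subtrees and are independent. By (\ref{eq:away}),
$\bP(\im Y_s<\delta)\le\varepsilon$. We have
\[
\Phi_x=f\circ\phi_1\circ\dots\circ\phi_j\circ f^{-1},\qquad
\phi_s(z)=-1/(W_{x_{s-1}}+Y_s+z).
\]

Call $s\in\{1,\dots,l\}$ \emph{good} if both $\im Y_{2s-1}$ and $\im Y_{2s}$ are
at least $\delta$. For good $s$, the set $\phi_{2s}(\Hp)$ lies in a disc of
Euclidean diameter $1/\delta$ in $\Hc$. The next translation moves this disc
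into $\{\im z\ge\delta\}$. So the image of $\phi_{2s-1}\circ\phi_{2s}$ has
diameter at most $L=\delta^{-2}$ for the hyperbolic metric $|dz|/\im z$.

In suitable disc coordinates this map takes values in $\{|u|\le\theta\}$, where
$\theta=\tanh(L/2)<1$. By the Schwarz--Pick lemma it is $\theta$-Lipschitz for
the hyperbolic metric. All the maps $\phi_s$ are $1$-Lipschitz. If more than
$l/2$ indices are good, we conclude that $R_x\le L\theta^{l/2-1}$.

The probability that at least $l/2$ indices are not good is at most
$2^l(2\varepsilon)^{l/2}=K^{-5l/2}$. There are $K^{2l}$ vertices $x$, and
$|a_x|R_x\le1$. Lemma \ref{Lem:var} and Step 1 now give
\[
v_{2l}(\nu_n)\le C_0\Bigl(\frac{4L}{c_*}\,\theta^{l/2-1}+K^{-l/2}\Bigr)
\qquad(n\ge n_0).
\]
The right-hand side tends to zero as $l\to\infty$. \qed

\noindent\emph{Proof of parts (b) and (c).}
Let $\mu^*$ be the law of $\Gamma$; if $e_*=0$, then $\mu^*=\mu$. The variable
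$Z^{j,n}$ has law $T^{j+n}\nu$, and $M_j\to f(\Gamma)$ in $L^2$. So Proposition
\ref{Prop:conv} shows that $T^n\nu\to\mu^*$, for all $\nu$ if $e_*=0$ and for
all non-real $\nu$ if $e_*>0$. By continuity $\mu^*$ is a solution. Together
with part (a), this shows that $\mu$ and $\mu^*$ are the only solutions. Part
(b) follows.

Let $e_*>0$. Then $\mu^*(\R)<1$, and the identity $\mu^*(\R)=\mu^*(\R)^K$ forces
$\im\Gamma>0$ almost surely. Let $(Z_v)$ be the RTP with marginal $\mu^*$.
Proposition \ref{Prop:conv} with $\nu=\mu^*$ gives
$\bE|f(Z_\emptyset)-M_{2l}|^2\to0$. Hence $Z_\emptyset=\Gamma$, and this RTP is
endogenous.

Finally, $\Pi\mu^*$ is a real solution, so it equals $\mu$. For $g=f^k$, Lemma
\ref{Lem:basic}(c) gives
\[
\bE[g(X_\emptyset)\mid\cG_n]=P_n^\mu g(W)=P_n^{\mu^*}g(W)
=\bE[g(\Gamma)\mid\cG_n]\longrightarrow g(\Gamma)=\int g\,dm_\Gamma .
\]
Thus the conditional law of $X_\emptyset$ given $\cG$ is $m_\Gamma$. When
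$e_*=0$ this statement is immediate. \qed

\subsection{Identification with the Green Function}

\noindent\emph{Proof of part (d).}
Let $z_k\to E$ in $\Hp$. By (\ref{eq:green}), the laws of $G(z_k)$ obey the tail
bound of Lemma \ref{Lem:basic}(a), and each of their limit points solves
(\ref{eq:RDE}). We first show that these laws converge to $\mu^*$. The only
possibility to exclude is that $e_*>0$ and some subsequence converges to $\mu$.

Suppose that this happens. Let $y_k>0$ be a median of $\im G(z_k)$, and put
$B_v^k=\mathbf 1\{\im G_v(z_k)\ge y_k\}$. Along a further subsequence,
$(G(z_k),B^k_\emptyset)$ converges in law to a pair $(X,B)$, where $X$ has law
$\mu$ and $\bP(B=1)\ge1/2$.

Fix $n$. From (\ref{eq:green}) we have
$\im G_v\ge|G_v|^2\sum_j\im G_{vj}$, and hence
\[
\im G(z_k)\ge y_kL_k,\qquad
L_k:=\sum_{|x|=n}B_x^k\prod_{v\prec x}|G_v(z_k)|^2 .
\]
So $\bP(L_k\le1)\ge1/2$. Let $(X_x,B_x)_{|x|=n}$ be i.i.d.\ copies of $(X,B)$,
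independent of the potentials, and put $h(t)=F_n(W,(X_x+tB_x))$. By continuous
mapping and (\ref{eq:ward}), $L_k$ converges in law to $h'(0)$. Therefore
$\bP(h'(0)\le1)\ge1/2$. As $h(0)$ is real, Fact \ref{F:julia} yields
\[
\bP(\im h(i\varepsilon)\le\varepsilon)\ge1/2\qquad(\varepsilon>0).
\]

The law of $h(i\varepsilon)$ is $T^n\nu_\varepsilon$, where $\nu_\varepsilon$ is
the law of $X+i\varepsilon B$. This law is non-real and does not depend on $n$.
Letting $n\to\infty$ and using part (c), we get $\mu^*(\im
z\le\varepsilon)\ge1/2$ for every $\varepsilon>0$. This contradicts
$\mu^*(\R)=0$.

So the law of $G(z_k)$ tends to $\mu^*$. For fixed $j$, apply (\ref{eq:green})
on the first $j$ levels, and recall that the RTP with marginal $\mu^*$ has root
$\Gamma$. We find that $((W_v)_{|v|<j},G(z_k))$ converges in law to
$((W_v)_{|v|<j},\Gamma)$. By Lemma \ref{Lem:basic}(c), $M_j$ is a bounded
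continuous function of $(W_v)_{|v|<j}$. Thus
$\|f(G(z_k))-M_j\|_2\to\|M-M_j\|_2$, and
\[
\limsup_k\|f(G(z_k))-M\|_2\le2\|M-M_j\|_2 .
\]
Letting $j\to\infty$ completes the proof of Theorem \ref{Thm:main}. \qed

\noindent\emph{Proof of Corollary \ref{Cor}.}
By part (d), the function $z\mapsto1-\bE|f(G(z))|^2$ on $\Hp$ has the
unrestricted limit $e_*(E)$ at every real $E$. So $e_*$ is continuous, and
$\mathcal N=\{e_*>0\}$ is open.

The absolutely continuous part of the spectral measure has density
$\pi^{-1}\im G(E+i0)$. By the theorems of Fatou and Fubini, for almost every $E$
the limit $G(E+i0)$ exists almost surely, and by part (d) it equals $\Gamma$.
Its imaginary part is then almost surely positive if $E\in\mathcal N$, and
almost surely zero otherwise. A second application of Fubini's theorem
finishes the proof. \qed

\section{Final Remarks}
\label{Sec:Remarks}

\noindent
(a) Both alternatives of Theorem \ref{Thm:main} occur. For a uniform potential,
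there is absolutely continuous spectrum at weak disorder \cite{Klein,ASW}, and
there is none at strong disorder \cite{AM}. By Corollary \ref{Cor}, the real RTP
is non-endogenous on a non-empty open set of energies in the first regime, and
endogenous at every energy in the second. We do not locate the set
$\mathcal N$ in general, and we make no claim about the type of the singular
spectrum.

\medskip\noindent
(b) Some disorder is necessary for uniqueness. If $V=0$ and $|E|>2\sqrt K$, the
two roots of $Kx^2+Ex+1=0$ give two real solutions. Our proof uses (H) to
obtain the density bounds of Section \ref{Sec:Technical}. It does not cover
singular potentials such as the Bernoulli law.

\medskip\noindent
(c) In the non-endogenous case, the randomness that the potentials fail to
determine is explicit. We have $X_\emptyset=\re\Gamma+Y\im\Gamma$, where $Y$ is
standard Cauchy and independent of $\cG$. In this way the real RTP, which is
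defined without any imaginary part, determines the complex Green function.

\section*{Appendix}

We record the classical facts used above. For Hardy spaces see \cite{Garnett}.

\begin{Fact}
\label{F:cauchy}
\begin{itemize}
\item[(i)] $\int g\,dm_z=g(z)$ for $g\in\cA$ and $z\in\Hc$.
\item[(ii)] $m_z*m_{z'}=m_{z+z'}$, and $Jm_z=m_{-1/z}$ for $z\ne0$.
\item[(iii)] $m*m\le2m$. For every non-zero finite positive measure $\kappa$
there is $c>0$ with $\kappa*m\ge cm$. Also $m_z\ge cm$, uniformly for $z$ in a
compact subset of $\Hp$.
\item[(iv)] $\int|z-y+i|^{-2}\,m(dy)\le2|z+i|^{-2}$ for $z\in\Hp$.
\end{itemize}
\end{Fact}

\pf For $z\in\Hp$, the law $m_z$ has density $\im z/(\pi|x-z|^2)$ and is
harmonic measure at $z$. This gives (i) and the second half of (ii). The first
half follows from characteristic functions. For (iii), use the explicit
densities and the inequality $1+(y-x)^2\le2(1+x^2)(1+y^2)$. For (iv), write
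$z+i=a+ib$ with $b>1$. By (ii), the integral equals
$(b+1)/\bigl(b(a^2+(b+1)^2)\bigr)$. \qed

\begin{Fact}
\label{F:B}
\begin{itemize}
\item[(i)] The map $\sigma\mapsto S_\sigma$ is a bijection from $\fB$ onto the
complex Banach space of holomorphic functions $S$ on $\Hp$ for which
$|z+i|^2|S(z)|$ is bounded. Every $\sigma\in\fB$ has mass zero and satisfies
$|\sigma|\le\|\sigma\|m$.
\item[(ii)] $\int g\,d(\bar\zeta\cdot\sigma)=\zeta\int g\,d\sigma$ for
$g\in\cA$ and $\sigma\in\fB$.
\item[(iii)] If $\kappa$ is a real measure with $|\kappa|\le Cm$, then
$\sigma\mapsto\sigma*\kappa$ is complex-linear on $\fB$, with norm at most
$2C$.
\item[(iv)] If $\sigma$ is finite, has mass zero and has no atom at $0$, then
$S_{J\sigma}(z)=z^{-2}S_\sigma(-1/z)$. In particular $J$ is a complex-linear
isometry of $\fB$.
\end{itemize}
\end{Fact}

\pf A function $S$ as in (i) belongs to the Hardy spaces $H^1$ and $H^2$. It is
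therefore the transform of the measure $\pi^{-1}\im S(x+i0)\,dx$, and
$\int gS\,dx=0$ for all $g\in\cA$. This and Stieltjes inversion give (i). It
also gives
\[
\int g\,d\sigma=-\frac1{2\pi i}\int g\,\overline{S_\sigma}\,dx,
\]
which proves (ii). Part (iii) follows from $S_{\sigma*\kappa}(z)=\int
S_\sigma(z-y)\kappa(dy)$ and Fact \ref{F:cauchy}(iv). For (iv), use
\[
\frac1{-1/x-z}=-\frac1z+\frac1{z^2}\,\frac1{x+1/z},\qquad
|-1/z+i|=\frac{|z+i|}{|z|}.
\]
\qed

The next fact is an elementary form of Julia's lemma.

\begin{Fact}
\label{F:julia}
Let $h$ be a rational function with real coefficients that maps $\Hp$ into
$\Hc$ and is finite at $0$. Then $|h(i\varepsilon)-h(0)|\le\varepsilon h'(0)$
for $\varepsilon>0$. If $|h|\le1/\ell$ on $(-r,r)$, then $h'(0)\le4/(r\ell)$.
\end{Fact}

\pf We can write $h(t)=a+bt+\sum_jc_j/(t_j-t)$, with $a$ and $t_j$ real,
$b\ge0$ and $c_j>0$. Then $h'(0)=b+\sum_jc_j/t_j^2$, and the first inequality
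follows from $|t_j-i\varepsilon|\ge|t_j|$. Under the second hypothesis all
$|t_j|\ge r$, so $h'\ge h'(0)/4$ on $(-r,r)$. Integrate over this interval. \qed

\begin{Fact}[Earle and Hamilton \cite{EH}]
\label{F:EH}
Let $\cD$ be a bounded open convex subset of a complex Banach space, and let
$h:\cD\to\cD$ be holomorphic. Suppose that $\cD$ contains the open ball of radius
$\varepsilon>0$ around every point of $h(\cD)$. Then the diameter of $h^n(\cD)$
decays geometrically.
\end{Fact}

\pf We include the argument because we need the uniform rate. Let $d$ be the
diameter of $\cD$, and put $t=\varepsilon/(2d)$. If $\varphi$ maps the unit disc
holomorphically into $\cD$, then so does
\[
h\circ\varphi+t\bigl(h\circ\varphi-h(\varphi(0))\bigr).
\]
Repeating this operation $n$ times and applying Cauchy's estimate at $0$ gives
\[
(1+t)^n\|Dh^n(\varphi(0))\varphi'(0)\|\le d .
\]
Let $x$ lie in the convex hull of $h(\cD)$. By convexity we may take
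$\varphi(\zeta)=x+\varepsilon\zeta y$ for any unit vector $y$. Hence
$\|Dh^n(x)\|\le d\varepsilon^{-1}(1+t)^{-n}$. Integration along segments bounds
the diameter of $h^{n+1}(\cD)$ by $d^2\varepsilon^{-1}(1+t)^{-n}$. \qed

\end{document}
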